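\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}

\title{Topology of real algebraic sets\\ of bounded height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the total Betti number of a subset of $\R^n$ defined by integer polynomial equations of degree $d$ and height $H$ is $O\big((d^n\log 2dH)^{n/(n+1)}\big)$. Conversely, for $\log 2H\le d$, we obtain hypersurfaces with at least a constant times $(d^n\log 2H)^{n/(n+1)}$ components. This gives the sharp form in every dimension of Schur's bound on real roots, as soon as $H$ exceeds a fixed positive power of $d$. It also determines the exponent in the Bloch--P\'olya problem in several variables: for instance, the largest number of components of a plane curve with coefficients $0,\pm1$ is $d^{4/3+o(1)}$.
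\end{abstract}

\section*{Introduction}

Let $P_1,\dots,P_k\in\Z[x_1,\dots,x_n]$ be polynomials of degree at most $d$ and height at most $H$, the height being the largest modulus of a coefficient. Let $X\subset\R^n$ be their common zero set. We denote by $b_0(X)$ its number of connected components and by $b_*(X)$ the sum of its Betti numbers with coefficients in $\Z/2$. The Thom--Milnor inequality \cite{Mi}, \cite{Th} reads $b_*(X)\le d(2d-1)^{n-1}$, and the order $d^n$ is attained when $H$ is unrestricted. We ask how large $b_*(X)$ can be when both $d$ and $H$ are given.

For $n=1$ this is a classical problem, raised by Bloch and P\'olya \cite{BP} for the coefficients $0,\pm1$. Schur \cite{Sc} bounded the number of real roots by $C\sqrt{d\log 2dH}$, see also \cite{ET}. For $H=1$, Borwein, Erd\'elyi and K\'os \cite{BEK} removed the logarithm, and Jacob and Nazarov \cite{JN} showed that the order $\sqrt d$ is attained.

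In several variables, even the exponent of $d$ has to our knowledge not been determined. Assume for simplicity that $H$ grows at most polynomially with $d$. The equidistribution theorem of D'Andrea, Galligo and Sombra \cite{DGS} bounds by $d^{n-1/3+o(1)}$ the number of real solutions of a dense square system whose directional resultants do not vanish. Schur's inequality applied to an eliminant gives $d^{n-1/2+o(1)}$. On the other hand, systems with separated variables only reach $d^{n/2+o(1)}$. We show that the true exponent is $n^2/(n+1)$, which lies strictly between these two.

Throughout the paper, $n\ge2$, $d\ge 1$ and $H\ge1$ are integers.

\subsection{Betti numbers}

\begin{theo}\label{upper}
There is a constant $C$, depending only on $n$, such that every set $X\subset\R^n$ defined by integer polynomial equations of degree at most $d$ and height at most $H$ satisfies
$$ b_*(X)\le C\big(d^n\log (2dH)\big)^{\frac n{n+1}}. $$
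The same bound holds for subsets of $\R P^n$ defined by such homogeneous equations.
\end{theo}

The set $X$ may be singular or unbounded, and the number of equations is arbitrary.

\subsection{Prescribed components}

Let $1\le r\le n$. We call \emph{model of codimension $r$} a non-empty manifold $\Sigma=q^{-1}(0)$, where $q$ is a smooth map from the closed unit ball of $\R^n$ to $\R^r$ which has $0$ as a regular value and does not vanish on the unit sphere. A point is a model of codimension $n$. Up to scaling, every closed hypersurface of $\R^n$ is a model of codimension one.

\begin{theo}\label{lower}
For every model $\Sigma\subset\R^n$ of codimension $r$, there are $c>0$ and $d_0$ with the following property. If $d\ge d_0$ and $\log(2H)\le d$, then there exist integer polynomials $P_1,\dots,P_r$ of degree at most $d$ and height at most $H$ whose common zero set in $\R^n$ contains at least
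$$ c\big(d^n\log (2H)\big)^{\frac n{n+1}} $$
disjoint open and closed subsets diffeomorphic to $\Sigma$. Along these subsets, $dP_1,\dots,dP_r$ are linearly independent.
\end{theo}

When $d^\epsilon\le H\le e^d$ for a fixed $\epsilon>0$, Theorem \ref{upper} is therefore sharp up to a constant factor. It is sharp for each Betti number $b_i$, $0\le i<n$, of a hypersurface (take $\Sigma=S^i\times S^{n-1-i}$), and for the number of non-degenerate real solutions of a square system (take a point). For smaller $H$, our two bounds differ by a factor $O((\log 2d)^{n/(n+1)})$, which we have not been able to remove.

\subsection{Small and large coefficients}

Recall that a smooth real projective hypersurface is maximal when its real and complex loci have the same total Betti number, which is then equivalent to $d^n$. The two ends of the range of $H$ give the following.

\begin{coro}\label{cor}
There are constants $c,C>0$, depending only on $n$, such that for $d$ large enough:
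\begin{enumerate}
\item The largest number of components of a hypersurface of $\R^n$ of degree at most $d$ with coefficients in $\{-1,0,1\}$ lies between
$$c\,d^{\frac{n^2}{n+1}}\qquad\text{and}\qquad C\,d^{\frac{n^2}{n+1}}(\log d)^{\frac n{n+1}}.$$
For plane curves, it lies between $cd^{4/3}$ and $Cd^{4/3}(\log d)^{2/3}$.
\item Every integer equation of degree $d$ of a maximal hypersurface of $\R P^n$ has height at least $e^{cd}$. On the other hand, some hypersurface of degree at most $d$ and height at most $e^d$ has at least $cd^n$ components.
\end{enumerate}
\end{coro}

\subsection{Strategy of the proof of Theorems \ref{upper} and \ref{lower}}

Write $L$ for the logarithm in either statement and set $m=(d^nL)^{1/(n+1)}$. Both proofs rest on the fact that, within distance $m/d$ of the points $(\pm1,\dots,\pm1)$, our polynomials behave like polynomials of degree $m$.

Morse theory reduces Theorem \ref{upper} to counting the real solutions of a square system. We split them into three classes, each of size $O(m^n)$. Solutions far from the points $(\pm1,\dots,\pm1)$ are few because the total height of the solutions is small. Solutions with Jacobian smaller than $e^{-m}$ are few because of the product formula. On the remaining ones the Bezoutian is a diagonal matrix, and it is very close to a matrix of rank $O(m^n)$. Controlling robust zeros by an approximation of lower degree is a known principle, see \cite{DL} and \cite{BPPSS}. Here the fragile zeros are controlled as well, by arithmetic.

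For Theorem \ref{lower}, we show that a non-zero integer polynomial cannot be smaller than $e^{-Cm}$ on the whole neighbourhood of $(1,\dots,1)$ just described. This extends a one-variable estimate of Borwein and Erd\'elyi \cite{BE}. The scale $d^{n/(n+1)}$, and the use of a well exposed point of the support, already occur in the bounds on vanishing orders of K\'os, Ligeti and Sziklai \cite{KLS}, see also \cite{ZZ}. Since there are $e^{cm^{n+1}}$ polynomials and only $O(m)$ dyadic scales, some scale carries $e^{cm^n}$ well separated polynomials. An entropy count then shows that a combination of boundedly many of them reproduces $\Sigma$ in $cm^n$ places. Producing a given component with positive probability in each of many small balls is the scheme of \cite{NS} and \cite{GW} for Gaussian polynomials. Their explicit barriers are not available to us, and we use a dimension count on jets instead.

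\subsection{Description of the paper}

Section \ref{s1} bounds the number of real solutions of an integer system. Section \ref{s2} studies integer polynomials near the point $(1,\dots,1)$. Theorems \ref{upper} and \ref{lower} are proved in Section \ref{s3}, and Section \ref{s4} discusses the role of integrality and some remaining questions. The letters $c$ and $C$ denote positive constants which may change from line to line. They depend only on $n$, and also on $\Sigma$ once a model has been fixed.

\section{Real solutions of integer systems}\label{s1}

Denote by $\|f\|_1$ the sum of the moduli of the coefficients of a polynomial $f$. This norm is submultiplicative. In this section, $f_1,\dots,f_n\in\Z[x_1,\dots,x_n]$ have degree at most $d$ and satisfy $\|f_i\|_1\le e^L$, where $L\ge\log(2d)$. Let $J$ be their Jacobian determinant and
$$ Z=\{z\in\C^n \mid f_1(z)=\dots=f_n(z)=0,\ J(z)\ne0\}. $$
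This set is Galois invariant, and $\#Z\le d^n$ by B\'ezout's inequality.

\subsection{The Bezoutian}

\begin{lemma}\label{bez}
There is $\Delta\in\Z[x,y]$ of degree at most $n(d-1)$ such that $\|\Delta\|_1\le e^{2nL}$, $\Delta(x,x)=J(x)$, and $\Delta(z,w)=0$ whenever $z\ne w$ are common zeros of $f_1,\dots,f_n$.
\end{lemma}

\begin{proof}
Changing the variables from $y$ to $x$ one at a time, we write
$$f_i(x)-f_i(y)=\sum_j f_{ij}(x,y)(x_j-y_j),$$
with $\deg f_{ij}\le d-1$ and $\sum_j\|f_{ij}\|_1\le d\|f_i\|_1\le e^{2L}$. Set $\Delta=\det(f_{ij})$. We have $f_{ij}(x,x)=\partial_jf_i(x)$. If $z\neq w$ are common zeros, then $z-w$ lies in the kernel of $(f_{ij}(z,w))$.
\end{proof}

Apart from integrality and the norm bound, this classical construction applies to any system with complex coefficients.

\subsection{Heights of the solutions}

Let $h$ be the absolute logarithmic Weil height. We use the following standard facts, see \cite[Chapter 1]{BG}.
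\begin{itemize}
\item The sum of the heights of the roots of a non-zero $R\in\Z[t]$, counted with multiplicity, is at most $\log\|R\|_1$.
\item If $g\in\Z[x]$ is non-zero, then $h(g(z))\le\log\|g\|_1+\deg g\sum_jh(z_j)$.
\item If $\alpha$ runs over a full set of non-zero Galois conjugates, then both $\sum\log^+|\alpha|$ and $\sum\log^+|1/\alpha|$ are at most $\sum h(\alpha)$.
\end{itemize}
The last fact implies that for every $g\in\Z[x]$,
\begin{equation}\label{product}
\sum_{z\in Z,\ g(z)\ne0}\big|\log|g(z)|\big|\le2\sum_{z\in Z}h(g(z)).
\end{equation}

The next lemma is a form of the arithmetic Bernstein--Kushnirenko inequality, compare \cite{MS}. It matters that no term of order $d^n$ occurs, so we include a proof. It uses Canny's perturbation of Macaulay's matrix \cite{Ca}.

\begin{lemma}\label{height}
For every $j$, we have $\sum_{z\in Z}h(z_j)\le Cd^{n-1}L$, and at most $Cd^{n-1}$ points of $Z$ satisfy $z_j=0$.
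\end{lemma}

\begin{proof}
Take $j=1$ and write $x=(t,x')$. For $s\in\C$, set $f_1^s=f_1+s$ and $f_i^s=f_i+sx_i^d$ for $i\ge2$. Let $E$ be the set of monomials in $x'$ of degree at most $n(d-1)+1$, so that $\#E\le(nd)^{n-1}$.

To each $\mu\in E$ we attach a polynomial. If $\mu$ is divisible by some $x_i^d$, we choose such an $i$ and take $(\mu/x_i^d)f_i^s$. Otherwise $\deg\mu\le(n-1)(d-1)$, and we take $\mu f_1^s$. In both cases this polynomial is a combination of elements of $E$ with coefficients in $\Z[t,s]$. These coefficients form the rows of a square matrix $M(t)+sI$. Its determinant $D(t,s)$ is monic in $s$, and $\|D\|_1\le(1+e^L)^{\#E}$. Write
$$ D(t,s)=s^aR(t)+O(s^{a+1}),\qquad R\in\Z[t]\setminus\{0\}. $$
Then $\log\|R\|_1\le Cd^{n-1}L$.

Suppose that $k$ distinct non-degenerate zeros of $f^s$ have the same first coordinate $\tau$. For each of them, say $z=(\tau,z')$, the vector $(\mu(z'))_{\mu\in E}$ lies in the kernel of $M(\tau)+sI$. These $k$ vectors are independent. Indeed, if $\Delta^s$ is the Bezoutian of $f^s$, then $x'\mapsto\Delta^s((\tau,x'),z)$ lies in the span of $E$, and it vanishes at all the $k$ points except $z'$. Hence $k\le\#E$, and $D(\cdot,s)$ vanishes at $\tau$ to order at least $k$. The case $s=\tau=0$ gives the second assertion.

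By the implicit function theorem, the points of $Z$ deform to distinct non-degenerate zeros of $f^s$ for small $s$. Since $s^{-a}D(\cdot,s)$ tends to $R$, Hurwitz's theorem shows that $\prod_{z\in Z}(t-z_1)$ divides $R$. The first assertion follows.
\end{proof}

\subsection{Counting the real solutions}

\begin{prop}\label{system}
We have $\#(Z\cap\R^n)\le C(d^nL)^{n/(n+1)}$.
\end{prop}

\begin{proof}
If $L\ge d$, this follows from $\#Z\le d^n$. Otherwise set $m=(d^nL)^{1/(n+1)}$ and $\rho=m/d$, so that $L\le m\le d$.

By Lemma \ref{height} and (\ref{product}), the number of points of $Z$ with a coordinate satisfying $z_j=0$ or $\big|\log|z_j|\big|>\rho$ is at most
$$Cd^{n-1}L/\rho=Cm^n.$$
Next, $\|J\|_1\le e^{2nL}$ and $\deg J\le nd$, so Lemma \ref{height} gives $\sum_{z\in Z}h(J(z))\le Cd^nL$. By (\ref{product}), the number of points of $Z$ with $|J(z)|<e^{-m}$ is at most
$$Cd^nL/m=Cm^n.$$

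Every other real point of $Z$ satisfies $|J(z)|\ge e^{-m}$ and lies in one of the cubes $\sigma+[-2\rho,2\rho]^n$, $\sigma\in\{\pm1\}^n$. Fix $\sigma$ and let $W$ be the set of such points in the corresponding cube. For $w\in W$ and $x$ in the polydisc of centre $\sigma$ and radius $4\rho$,
$$ |\Delta(x,w)|\le e^{2nL}(1+4\rho)^{nd}\le e^{6nm}. $$
Let $T_w$ be the Taylor polynomial of order $\ell$ of $\Delta(\cdot,w)$ at $\sigma$. Cauchy's inequalities on the lines through $\sigma$ give $|\Delta(x,w)-T_w(x)|\le 2^{-\ell}e^{6nm}$ on the cube. Since $\log d\le m$, we can choose $\ell\le Cm$ so that this error is less than $d^{-n}e^{-m}$.

By Lemma \ref{bez}, the matrix $(\Delta(z,w))_{z,w\in W}$ is diagonal, with diagonal entries of modulus at least $e^{-m}$. Its size is at most $d^n$, so $(T_w(z))_{z,w\in W}$ is strictly diagonally dominant, hence invertible. The polynomials $T_w$ are thus linearly independent, and $\#W\le(\ell+1)^n\le Cm^n$.
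\end{proof}

\section{Integer polynomials near the point $(1,\dots,1)$}\label{s2}

In this section, we assume that $L=\log(2H)\le d$ and set
$$ m=(d^nL)^{\frac1{n+1}},\qquad \rho=\frac md=\Big(\frac Ld\Big)^{\frac1{n+1}}\le1. $$
Note that $L/\rho^n=m$ and $\log((d+1)^nH)\le Cm$. We call a polynomial \emph{admissible} if it has integer coefficients, height at most $H$ and degree at most $d$ in each variable. For $u\in\C^n$, we write $e^u=(e^{u_1},\dots,e^{u_n})$.

\subsection{A lower bound}

\begin{prop}\label{sep}
For every non-zero admissible polynomial $P$, there is $u\in\C^n$ with $|u|\le C\rho$ and $|P(e^u)|\ge e^{-Cm}$.
\end{prop}

We first choose a direction in which few monomials of $P$ compete with the dominant one. Set $\tau_0=\rho^{1-n}\ge1$.

\begin{lemma}\label{direction}
Let $A\subset\{0,\dots,d\}^n$ be non-empty. There exist $\alpha_0\in A$ and $v\in[1,3]^n$ such that:
\begin{enumerate}
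\item $v\cdot(\alpha_0-\alpha)>0$ for every $\alpha\in A\setminus\{\alpha_0\}$;
\item $\sum_{\alpha\in A}e^{-\tau v\cdot(\alpha_0-\alpha)}\le e^{CL}(1+\tau_0/\tau)^{n+1}$ for every $\tau>0$;
\item the image of the tube $\{tv+\theta \mid t\in[-\tau_0,\tau_0],\ \theta\in\R^n,\ |\theta|\le\rho\}$ in the torus $(\R/2\pi\Z)^n$ has measure at least $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\alpha\in A$, let $K_\alpha$ be the set of $w\in[1,2]^n$ such that $\alpha$ maximizes $\gamma\mapsto w\cdot\gamma+|\gamma|^2/(2d)$ on $A$. These closed sets cover $[1,2]^n$. If $v\in K_{\alpha_0}+\alpha_0/d$, then maximality reads
\begin{equation}\label{parab}
v\cdot(\alpha_0-\alpha)\ge\frac{|\alpha_0-\alpha|^2}{2d}\qquad\text{for all }\alpha\in A.
\end{equation}
This implies the first property, and shows that $v$ determines $\alpha_0$. The translates $K_\alpha+\alpha/d$ are therefore disjoint, and their union is a subset of $[1,3]^n$ of measure at least one. It suffices to ensure each of the other two properties by discarding a set of $v$ of measure at most $1/4$.

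Let $S_v(\tau)$ be the sum of $e^{-\tau v\cdot\beta}$ over all $\beta\in\Z^n\setminus\{0\}$ with $v\cdot\beta\ge|\beta|^2/(2d)$. By (\ref{parab}), the sum in the second property is at most $1+S_v(\tau)$. Integrating each term in the direction of $\beta$ first, we get
$$ \int_{[1,3]^n}S_v(\tau)\,dv\le C\sum_{\beta\ne0}\frac{e^{-\tau|\beta|^2/(2d)}}{\tau|\beta|}
\le\frac C\tau\Big(\frac d\tau\Big)^{\frac{n-1}2}=CL^{\frac{n-1}2}\Big(\frac{\tau_0}\tau\Big)^{\frac{n+1}2}. $$
By Markov's inequality, outside a set of measure $1/4$,
$$ \sum_{k\ge0}2^{-k(n+1)}S_v(2^{-k}\tau_0)\le CL^{\frac{n-1}2}. $$
Since $S_v$ is non-increasing and $L\ge\log2$, the second property follows.

Finally, let $0<\epsilon\le1$ and consider the thinner tube in which $|\theta|\le\epsilon\rho$. Its volume is at least $c\,\epsilon^{n-1}\rho^{n-1}\tau_0=c\,\epsilon^{n-1}$. If it does not inject into the torus, then $|2\pi\beta-tv|\le2\epsilon\rho$ for some $\beta\in\Z^n\setminus\{0\}$ and $|t|\le2\tau_0$. This forces $|\beta|\le C\tau_0$ and $|t|\ge c|\beta|$, so that $v$ lies within $C\epsilon\rho/|\beta|$ of the line $\R\beta$. The set of such $v\in[1,3]^n$ has measure at most
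$$ C\sum_{0<|\beta|\le C\tau_0}\Big(\frac{\epsilon\rho}{|\beta|}\Big)^{n-1}\le C\epsilon^{n-1}\rho^{n-1}\tau_0=C\epsilon^{n-1}. $$
This is at most $1/4$ for some $\epsilon$ depending only on $n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sep}]
Apply Lemma \ref{direction} to the support of $P=\sum a_\alpha x^\alpha$, and set $g(u)=e^{-\alpha_0\cdot u}P(e^u)$. For $\operatorname{Re}s>0$ and $\theta\in\R^n$,
\begin{equation}\label{major}
|g(sv+i\theta)|\le e^{CL}\Big(1+\frac{\tau_0}{\operatorname{Re}s}\Big)^{n+1}.
\end{equation}
As $\log|g|$ is plurisubharmonic, the mean of $\theta\mapsto\log|g(\tau v+i\theta)|$ over the torus is a convex function of $\tau\in\R$. It tends to $\log|a_{\alpha_0}|\ge0$ as $\tau\to+\infty$, by the first property of Lemma \ref{direction}. This mean is therefore non-negative for every $\tau$.

For $\tau=\tau_0$, the function under the mean is at most $CL$ by (\ref{major}). By the third property of Lemma \ref{direction}, it is thus at least $-CL$, with a larger constant, at some point $tv+\theta$ of the tube. In other words,
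$$ |g(s_*v+i\theta)|\ge e^{-CL},\qquad s_*=\tau_0+it,\quad|t|\le\tau_0,\quad|\theta|\le\rho. $$

Consider the entire function $\psi(s)=(s/\tau_0)^{2n+2}g(sv+i\theta)$ on the disc $\{|s-2\tau_0|\le2\tau_0\}$. There $|s|\le4\tau_0$ and $|s|^2\le4\tau_0\operatorname{Re}s$, so (\ref{major}) gives $|\psi|\le e^{CL}$. On the other hand, $|\psi(s_*)|\ge e^{-CL}$ and $|s_*-2\tau_0|\le\sqrt2\,\tau_0$. Seen from $s_*$, the boundary arc $\Gamma$ on which $|s|\le\rho$ has harmonic measure at least $c\rho/\tau_0=c\rho^n$. The subharmonicity of $\log|\psi|$ yields
$$ \max_\Gamma\log|\psi|\ge-CL/\rho^n=-Cm. $$
Let $s\in\Gamma$ realize this maximum and set $u=sv+i\theta$. Then $|u|\le C\rho$. Since $|s|\le\tau_0$ and $\alpha_0\cdot\operatorname{Re}u\ge0$, we get $|P(e^u)|\ge|g(u)|\ge|\psi(s)|$.
\end{proof}

\subsection{Separated families}

To a polynomial $P$ we attach the entire function
$$ G_P(y)=e^{-(y_1^2+\dots+y_n^2)/m}\,P(e^{y/d}), $$
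which is real on $\R^n$. We write $y=\xi+i\eta$ and $\|G\|=\sup_{\R^n}|G|$.

\begin{prop}\label{family}
There are constants $c_0>0$ and $C_0\ge1$, depending only on $n$, with the following property. There exist $\lambda>0$ and a set $\cG$ of functions of the form $G_P/\lambda$, with $P$ admissible, such that:
\begin{enumerate}
\item $\log\#\cG\ge c_0m^n$;
\item $|G(\xi+i\eta)|\le e^{C_0|\eta|}$ for every $G\in\cG$, $\xi\in\R^n$ and $|\eta|\le m$;
\item any two elements of $\cG$ differ by more than $1/2$ at some point of $[-C_0m,C_0m]^n$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $P\ne0$ be admissible. Since $|P(e^{y/d})|\le(d+1)^nHe^{\sqrt n|\xi|}$,
\begin{equation}\label{gauss}
\log|G_P(\xi+i\eta)|\le C_1m-\frac{|\xi|^2}{2m}+\frac{|\eta|^2}m.
\end{equation}
By the three lines theorem, $\Lambda(\eta)=\log\sup_\xi|G_P(\xi+i\eta)|$ is convex. Proposition \ref{sep} provides $\eta$ with $|\eta|\le Cm$ and $\Lambda(\eta)\ge-Cm$, while $\Lambda(2\eta)\le Cm$ by (\ref{gauss}). Hence $\Lambda(0)\ge2\Lambda(\eta)-\Lambda(2\eta)\ge-C_2m$. We have proved that
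\begin{equation}\label{range}
e^{-C_2m}\le\|G_P\|\le e^{C_1m}.
\end{equation}

Let $\cF$ be the set of admissible polynomials with non-negative coefficients. It satisfies $\log\#\cF=(d+1)^n\log(H+1)\ge m^{n+1}/2$, and the difference of two of its elements is admissible. Equip $\cF$ with the distance $\|G_{P-P'}\|$, and let $N(t)$ be the largest cardinality of a closed ball of radius $t$. By (\ref{range}), $N(t)=1$ for $t<e^{-C_2m}$ and $N(t)=\#\cF$ for $t\ge e^{C_1m}$. Only $O(m)$ doublings separate these two values, so there is $\lambda\ge e^{-C_2m}$ with
$$ N(\lambda)\ge e^{c_0m^n}N(\lambda/2). $$
Choose a ball of radius $\lambda$ with $N(\lambda)$ elements, and denote its centre by $P_0$. In this ball, choose a maximal subset $\cF'$ whose mutual distances exceed $\lambda/2$. The balls of radius $\lambda/2$ centred on $\cF'$ cover it, so $\#\cF'\ge e^{c_0m^n}$. Set $\cG=\{G_{P-P_0}/\lambda\mid P\in\cF'\}$.

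Every $G\in\cG$ satisfies $\|G\|\le1$. By (\ref{gauss}), it satisfies $\log|G|\le(C_1+C_2+1)m$ when $|\eta|=m$. The three lines theorem gives the second property. Finally, if $C_0$ is large, (\ref{gauss}) shows that $|G|\le1/8$ on $\R^n\setminus[-C_0m,C_0m]^n$. This gives the third one.
\end{proof}

\subsection{Local models}\label{local}

Fix a model $\Sigma=q^{-1}(0)$ of codimension $r$. A $C^1$-small perturbation of $q$ does not change the diffeomorphism type of $\Sigma$, so we may assume that $q$ is a polynomial map, of degree $k\ge1$.

For $R\ge1$, let $Q=[-R,R]^n$. Let $\cB_R$ be the set of holomorphic functions on the open polydisc of centre $0$ and radius $6R$ which are real at real points, bounded by $e^{6\sqrt nC_0R}$, and bounded by one on $Q$. By Montel's theorem, $\cB_R$ is compact for locally uniform convergence. We say that functions are \emph{separated} on a cube if their mutual distances in the supremum norm of this cube are at least $1/8$.

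\begin{lemma}\label{jets}
Let $\kappa>0$. If $R$ is large enough, in terms of $n$, $k$ and $\kappa$, then the following holds. Let $G_1,\dots,G_T\in\cB_R$ be separated on $Q$, with $T\ge e^{\kappa R^n}$, and let $V$ be their real span. Then at some interior point of $Q$, every real $k$-jet is the jet of an element of $V$.
\end{lemma}

\begin{proof}
Assume the contrary. The rank of the map sending $g\in V$ to its $k$-jet at $y$ is constant on some real ball inside $Q$, and this map is nowhere onto. On a smaller ball, we thus find real analytic functions $a_\gamma$, not all zero, such that $\sum_{|\gamma|\le k}a_\gamma\partial^\gamma g=0$ for every $g\in V$. Let $\gamma_0$ be the largest index, in graded lexicographic order, with $a_{\gamma_0}\not\equiv0$. Near a point $y_0$ where $a_{\gamma_0}\neq0$,
$$ \partial^{\gamma_0}g=-\sum_{\gamma<\gamma_0}\frac{a_\gamma}{a_{\gamma_0}}\,\partial^\gamma g. $$
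Differentiating this relation expresses every $\partial^{\gamma}g(y_0)$ with $\gamma\in\gamma_0+\N^n$ linearly in terms of derivatives of smaller index. By induction, the $\ell$-jet of $g$ at $y_0$ is determined by the $\partial^\gamma g(y_0)$ with $|\gamma|\le\ell$ and $\gamma\notin\gamma_0+\N^n$. Hence the Taylor polynomials of order $\ell$ at $y_0$ of the elements of $V$ form a space of dimension
$$D\le k(\ell+1)^{n-1}.$$

The $G_j$ are bounded by $e^{CR}$ on the polydisc of centre $y_0$ and radius $4R$, and $Q$ lies in the one of radius $2R$. For some $\ell\le CR$, their Taylor polynomials therefore approximate them within $1/32$ on $Q$. In the supremum norm of $Q$, we obtain $T$ vectors of norm at most $2$ with mutual distances at least $1/16$, in a space of dimension $D$. Comparing volumes gives $T\le65^D$, whence $\kappa R^n\le CkR^{n-1}$. This fails for large $R$.
\end{proof}

\begin{defi}
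A smooth map $g$ from a cube to $\R^r$ \emph{realizes} $\Sigma$ if there is a closed ball $B$ in the interior of the cube such that $g$ does not vanish on $\partial B$, $0$ is a regular value of $g_{|B}$, and $g^{-1}(0)\cap B$ is diffeomorphic to $\Sigma$.
\end{defi}

This property is open in the $C^1$ topology, and is preserved when $g$ is multiplied by a smooth positive function.

\begin{prop}\label{uniform}
Let $\kappa$ and $R$ be as in Lemma \ref{jets}, and $T=\lceil e^{\kappa R^n}\rceil$. There exist an integer $A\ge1$ and $\delta>0$ with the following property. For all $G_1,\dots,G_T\in\cB_R$ separated on $Q$, there is an $r\times T$ integer matrix $(c_{ij})$ with $|c_{ij}|\le A$ such that every smooth map within $\delta$ of $(\sum_jc_{ij}G_j)_{1\le i\le r}$ in $C^1(Q)$ realizes $\Sigma$.
\end{prop}

\begin{proof}
Fix such a tuple, a point $y_0$ given by Lemma \ref{jets}, and a linear right inverse of the $k$-jet map at $y_0$. Let $g_s\in V^r$ be the image under this inverse of the polynomial map $s^kq((y-y_0)/s)$, whose coefficients remain bounded as $s\to0^+$. By Taylor's formula, $z\mapsto s^{-k}g_s(y_0+sz)$ converges to $q$ in $C^1$ on the unit ball. So $g_s$ realizes $\Sigma$ for small $s$.

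By openness, the coefficients of $g_s$ on $G_1,\dots,G_T$ can be replaced by rational numbers, and then by integers after scaling. By openness again, there is $\delta>0$ for which this integer matrix suits all nearby tuples. The separated tuples form a compact subset of $\cB_R^T$, so finitely many such neighbourhoods cover it.
\end{proof}

\section{Proof of the theorems}\label{s3}

\subsection{Proof of Theorem \ref{upper}}

We may assume that $X\ne\R^n$ and that its equations $P_i$ are linearly independent, so that there are at most $(d+1)^n$ of them. Then $X$ is the zero set of $P=\sum P_i^2$, which has degree at most $2d$ and satisfies $\log\|P\|_1\le C\log(2dH)$. For $a\in\Z^n$, the function
$$ \phi_a(x)=|x-a|^2-2\log P(x) $$
is proper and bounded from below on $U=\R^n\setminus X$. Its gradient is $-2f/P$, where
$$ f_i=\partial_iP-(x_i-a_i)P,\qquad 1\le i\le n. $$
Its non-degenerate critical points are thus non-degenerate real zeros of $f$.

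We claim that $\phi_a$ is a Morse function for some $a\in\Z^n$ with $|a|\le Cd^{n+2}$. Let $Y$ be the set of $(x,a,t)\in\C^{2n+1}$ such that $tP(x)=1$, $f=0$ and $\det(\partial f_i/\partial x_j)=0$. Its projection to the $a$-space is the set of critical values of $x\mapsto x-\nabla P/P$. This is a constructible set of measure zero, so its Zariski closure is a proper subvariety. By B\'ezout's inequality, the sum of the degrees of the irreducible components of $Y$ is at most $Cd^{n+2}$. This sum does not increase under a linear projection, and a proper subvariety for which it equals $e$ lies in a hypersurface of degree at most $e$, see \cite{He}. Such a hypersurface cannot contain $\{0,\dots,e\}^n$, which proves the claim.

For this $a$, the $f_i$ are integer polynomials of degree at most $2d+1$, and $\log\|f_i\|_1\le C\log(2dH)$. The Morse inequalities and Proposition \ref{system} give
$$ b_*(U)\le C\big(d^n\log(2dH)\big)^{\frac n{n+1}}. $$
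Poincar\'e duality on $U$ and the exact sequence of cohomology with compact supports give $\dim H^*_c(X)\le b_*(U)+1$.

Let $B$ be a large closed ball. By the conic structure of $X$ at infinity \cite{BCR}, the set $X$ retracts by deformation onto $X\cap B$, and $H_c^*(X)=H^*(X\cap B,X\cap\partial B)$. Therefore
$$ b_*(X)\le\dim H^*_c(X)+b_*(X\cap\partial B). $$
A stereographic projection from a point outside $X$ identifies $X\cap\partial B$ with a subset of $\R^{n-1}$ defined by equations of degree at most $2d$. The Thom--Milnor inequality bounds its total Betti number by $Cd^{n-1}$. Since $n-1<n^2/(n+1)$, the affine case is proved.

For $X\subset\R P^n$, the number $b_*(X)$ is at most the sum of the $\dim H^*_c(X\cap\R^j)$ over the standard cells $\R^j$, $0\le j\le n$. We have just bounded the term $j=n$. The same Morse argument, with B\'ezout's inequality in place of Proposition \ref{system}, bounds the other terms by $Cd^{n-1}$. \qed

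\subsection{Proof of Theorem \ref{lower} when $m$ is large and $\rho$ is small}\label{main}

We keep the notation of Section \ref{s2} and let $\cG$ be given by Proposition \ref{family}. Set $\kappa=\frac14c_0(2C_0)^{-n}$. Fix $R$ as in Lemma \ref{jets} with $\kappa R^n\ge2$, and let $T$, $A$, $\delta$ be given by Proposition \ref{uniform}. Cover $\cB_R$ by $M\ge3$ open balls of radius $1/8$ in $C^0(Q)$, and set $\epsilon=1/\log M$. All these constants depend only on $n$ and $\Sigma$.

Assume that $m\ge6\sqrt nR$. Cover $[-C_0m,C_0m]^n$ by $\nu=\lceil C_0m/R\rceil^n$ translates $Q_1,\dots,Q_\nu$ of $Q$ with disjoint interiors, contained in $[-2C_0m,2C_0m]^n$. By the choice of $\kappa$,
\begin{equation}\label{ent}
\log\#\cG\ge4\kappa R^n\nu.
\end{equation}
By Proposition \ref{family}, every real translate of an element of $\cG$ belongs to $\cB_R$. The results of \S\ref{local} thus apply on each cube $Q_p$.

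Let $G$ be a uniformly distributed element of $\cG$. We call $Q_p$ \emph{poor} if some union of $T$ open balls of radius $1/8$ in $C^0(Q_p)$ contains $G_{|Q_p}$ with probability at least $1-\epsilon$. We call it \emph{rich} otherwise.

\begin{lemma}\label{rich}
At least $\epsilon\nu$ cubes are rich.
\end{lemma}

\begin{proof}
We give $G$ a label on each cube. On a poor cube, the label is the first of the $T$ chosen balls which contains $G_{|Q_p}$, if there is one. In all other cases, it is the first of the $M$ balls covering $\cB_R$, transported to $Q_p$, which contains $G_{|Q_p}$. Two functions with the same labels differ by at most $1/4$ on every cube. By Proposition \ref{family}, the labels therefore determine $G$.

The Shannon entropy of the label is at most $\log M$ on a rich cube. On a poor cube, it is at most
$$\log2+\log T+\epsilon\log M\le\kappa R^n+3.$$
If $\nu'$ is the number of rich cubes, the subadditivity of entropy and (\ref{ent}) give
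$$ 4\kappa R^n\nu\le(\kappa R^n+3)\nu+\nu'\log M. $$
Since $\kappa R^n\ge2$, we get $\nu'\ge\nu/\log M$.
\end{proof}

Draw $G_1,\dots,G_T$ independently and uniformly in $\cG$. On a rich cube, given the previous draws, each $G_j$ lies at distance at least $1/8$ from all of them with probability at least $\epsilon$. The tuple is thus separated on this cube with probability at least $\epsilon^T$. By Lemma \ref{rich}, we can fix a tuple which is separated on at least $\epsilon^{T+1}\nu$ cubes.

Proposition \ref{uniform} attaches to each of these cubes one of at most $(2A+1)^{rT}$ matrices. So a single matrix $(c_{ij})$ serves for at least $cm^n$ cubes, which we call \emph{good}. On each good cube, every smooth map within $\delta$ of $g=(\sum_jc_{ij}G_j)_i$ in the $C^1$ norm realizes $\Sigma$.

It remains to form this combination without increasing the height. Set $K=AT$. Each $g_i$ is a sum of $K$ terms equal to $0$ or to some $\pm G_j$, so that
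$$ g_i=\frac1\lambda\sum_{l=0}^{K-1}G_{P_{il}} $$
with admissible polynomials $P_{il}$. Define
$$ P_i(x)=\sum_{l=0}^{K-1}x_1^l\,P_{il}(x_1^K,x_2,\dots,x_n). $$
The exponents of $x_1$ in distinct summands are distinct modulo $K$. Hence $P_i$ has height at most $H$. Its total degree is at most $(2K+n)d$. In the coordinates $x_1=e^{y_1/(Kd)}$ and $x_j=e^{y_j/d}$, $j\ge2$, of the positive orthant,
$$ \frac1\lambda e^{-|y|^2/m}P_i(x)=\frac1\lambda\sum_{l=0}^{K-1}e^{ly_1/(Kd)}\,G_{P_{il}}(y). $$
On our cubes $|y_1|\le2C_0m$, so the factors $e^{ly_1/(Kd)}$ are within $C\rho$ of $1$ in the $C^1$ norm. The functions $G_{P_{il}}/\lambda$ are bounded in $C^1$ by Cauchy's inequalities. The right-hand side is therefore within $C\rho$ of $g_i$, where $C$ depends only on $n$ and $\Sigma$.

Consequently there is $\rho_0\in(0,1]$, depending only on $n$ and $\Sigma$, such that for $\rho\le\rho_0$ the map $(P_1,\dots,P_r)$ realizes $\Sigma$ on every good cube. This gives $cm^n$ disjoint copies of $\Sigma$, which are open and closed in the common zero set and are cut out transversally.

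\subsection{Proof of Theorem \ref{lower}, general case}

Let $d$ be large and $\log(2H)\le d$. Set
$$ d'=\Big\lfloor\frac d{2K+n}\Big\rfloor,\qquad H'=\min\Big(H,\Big\lfloor\tfrac12\exp(\rho_0^{n+1}d')\Big\rfloor\Big). $$
Then $d'\ge cd$, $H'\ge1$ and $\log(2H')\ge c\log(2H)$. The parameters attached to $(d',H')$ satisfy $\rho\le\rho_0$ and $m\ge6\sqrt nR$. Thus \S\ref{main} provides polynomials of degree at most $d$ and height at most $H$, with at least
$$cm^n\ge c'\big(d^n\log (2H)\big)^{n/(n+1)}$$
copies of $\Sigma$. \qed

\section{Final remarks}\label{s4}

\subsection{The role of integrality}

Schur's inequality is an analytic statement. It holds for real coefficients, provided the two extreme ones are bounded away from zero. This is no longer the case for Theorem \ref{upper}. By \cite{JN}, there is a polynomial $p$ in one variable, of degree $d$ and with coefficients $\pm1$, which has at least $c\sqrt d$ distinct real roots. Let $q$ be a real polynomial of degree $d$ with $d$ distinct real roots. For every $\epsilon\neq0$, the system
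$$ p(x)=0,\qquad p(x)(1+y^d)+\epsilon q(y)=0 $$
has at least $cd^{3/2}$ isolated real solutions. Yet for small $\epsilon$ its coefficients are bounded, and those at the vertices of its Newton polygons are close to $\pm1$. The additional solutions have very small Jacobians. They are the ones that the product formula rules out in the proof of Proposition \ref{system}.

\subsection{Remaining questions}

Can $\log(2dH)$ be replaced by $\log(2H)$ in Theorem \ref{upper}? This would close the gap in Corollary \ref{cor}. Proposition \ref{sep} has no such loss, but the height estimates of Section \ref{s1} do. Does Theorem \ref{lower} hold for polynomials all of whose coefficients equal $\pm1$? Our construction takes differences, and so produces zero coefficients. Finally, the sets obtained in Theorem \ref{lower} are smooth along the copies of $\Sigma$, but we do not control them elsewhere. Can they be chosen smooth everywhere?

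\end{document}
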